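\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newcommand{\dd}{\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathrm g}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Ric}{\operatorname{Ric}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{prob*}{\sc Problem}
\newtheorem{mainthm}{\sc Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{\sc Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Exponentially many minimal spheres in ellipsoids]{Exponentially many minimal spheres\\ in elongated ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

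\begin{abstract}
We prove that the number of noncongruent embedded minimal $2$-spheres in a $3$-dimensional ellipsoid with semiaxes $a,b,c,d$ grows at least exponentially as $a\to+\infty$, whenever $b,c,d$ are not all equal. The spheres are stacks of cross-sections joined by catenoidal necks. The positions of the necks obey a twist map, which we show is chaotic for every cross-section that is not round.
\end{abstract}

\maketitle

\section{Introduction}

The ellipsoid
\[
E(a,b,c,d):=\Big\{x\in\R^4:\frac{x_1^2}{a^2}+\frac{x_2^2}{b^2}+\frac{x_3^2}{c^2}+\frac{x_4^2}{d^2}=1\Big\}
\]
meets each coordinate hyperplane in a totally geodesic $2$-sphere. These are called \emph{planar}, and they are the subject of a question in \cite[p.~127]{yau}:

\begin{prob*}[Yau, 1987]
Does $E(a,b,c,d)$ contain any nonplanar minimal $2$-spheres?
\end{prob*}

There are none in the round sphere, by Almgren \cite{almgren}, and no embedded ones in nearly round ellipsoids, by White \cite{white}. So ellipsoids show the sharpness of the theorem of Wang and Zhou \cite{wz} that every $3$-sphere with $\Ric>0$ contains four embedded minimal $2$-spheres.

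Elongated ellipsoids behave differently. Fix $b,c,d$, and let $N(a)$ be the number of congruence classes of nonplanar embedded minimal $2$-spheres in $E(a,b,c,d)$. Haslhofer and Ketover \cite{hk} proved that $N(a)\geq1$ for large $a$, and Talipov \cite{talipov} recently found three distinct nonplanar spheres for large $a$; see also Petrides \cite{petrides} for a spectral approach. If $b=c$, the rotationally invariant spheres solve an ODE, and Bettiol and Piccione \cite{bp} used global bifurcation to show that $\liminf N(a)/a\geq 1/2d$.

\subsection{Statement of main results}
We show that the growth of $N(a)$ is not linear, nor polynomial of any degree. No rotational symmetry is needed.

\begin{mainthm}\label{thmA}
If $b,c,d$ are not all equal, then
\[
\liminf_{a\to+\infty}\frac{\log N(a)}{a}>0 .
\]
\end{mainthm}

This includes all ellipsoids with distinct $b,c,d$, as well as the ellipsoids $E(a,b,b,d)$ of \cite{bp} with $b\neq d$. Theorem~\ref{thmA} follows from a symbolic coding of minimal spheres. Order the semiaxes so that $b\geq c\geq d$ and $b>d$. Let $S=E(a,b,c,d)\cap\{x_1=0\}$, which does not depend on $a$, and call $(\pm b,0,0)\in S$ its \emph{tips}.

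\begin{mainthm}\label{thmB}
There are $\kappa>0$ and $L\in\mathbb N$ with the following property. Let $a$ be sufficiently large, and set $m=\lfloor\kappa a\rfloor$, $k=\lfloor m/3L\rfloor$, and $i_j=\lceil m/3\rceil+jL$. For every word $\mathbf w\in\{0,1\}^k$, there is an embedded minimal $2$-sphere $\Sigma_{\mathbf w}\subset E(a,b,c,d)$ such that:
\begin{enumerate}[\rm (i)]
\item $\Sigma_{\mathbf w}$ consists of $m$ sheets, which are graphs over $S$ with small disks removed, joined consecutively by $m-1$ catenoidal necks;
\item each of the necks numbered $i_0,\dots,i_k$ lies over a point within distance $b/5$ of a tip, and the necks $i_{j-1}$ and $i_j$ lie near the same tip if and only if $\mathbf w_j=0$;
\item $\Sigma_{\mathbf w}$ has area between $\frac12m|S|$ and $2m|S|$, and Morse index at least $m-1$.
\end{enumerate}
\end{mainthm}

Hauswirth, Kilian, and Schmidt \cite{hks} proved that all properly embedded minimal annuli in $\mathbb S^2\times\R$ belong to a two-parameter family of periodic examples. Letting $a\to+\infty$, we find that nothing similar holds for any other ellipsoid.

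\begin{maincor}\label{corC}
If $S$ is not round, then every word in $\{0,1\}^\Z$ is realized, as in Theorem~\ref{thmB} {\rm(ii)}, by a properly embedded minimal annulus of bounded curvature in $S\times\R$. In particular, there are uncountably many noncongruent such annuli that are not periodic.
\end{maincor}

We prove no upper bound for $N(a)$, and our method does not improve on \cite{bp} when $b=c=d$.

\subsection{Overview of proofs}
We place the necks over an ellipse $\Gamma\subset S$ through the tips. To leading order, the horizontal forces on the necks vanish if and only if their positions form an orbit of a twist map determined by the conformal factor of $S$ (Section~\ref{sec:prelim}). The configurations that alternate between the two tips are hyperbolic. The heart of the paper is Section~\ref{sec:split}, where we prove that their separatrices never coincide. Since $S$ may be arbitrarily close to round, or far from it, we do not use perturbation theory. Instead, we use Jacobi's elliptic coordinates to continue the unstable manifold holomorphically over a whole disk, and show that a saddle connection is incompatible with a branch cut of the force. The idea of excluding saddle connections by complex continuation goes back to Ushiki \cite{ushiki}. His theorem concerns entire maps and does not apply here.

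In Section~\ref{sec:trap}, the splitting yields exponentially many trapping regions for the neck positions. We use sub- and supersolutions, in the spirit of Angenent \cite{angenent}. In Section~\ref{sec:glue}, we solve the minimal surface equation up to finitely many obstructions, with estimates that are uniform in the number of necks. This follows the linearized doubling method of Kapouleas \cite{kapouleas}, with linear theory on catenoids as in Mazzeo--Pacard \cite{mp}; balancing conditions for chains of necks are familiar from Traizet \cite{traizet}. Minimal spheres with arbitrarily long chains of necks accumulating on a \emph{stable} sphere appear in \cite{hnr,cdl}, and were recently constructed by gluing by Qiu and Yin \cite{qy}. Here $\Ric>0$, and the number of necks is proportional to $a$. To reach this range, in Section~\ref{sec:main} we determine the neck sizes from the exact flux identity, and then remove all obstructions with Brouwer's Theorem.

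\section{Preliminaries}\label{sec:prelim}

Throughout, $b\geq c\geq d$ and $b>d$. We write points of $S$ as $y=(y_2,y_3,y_4)$, denote its metric by $\g$, and set $\Gamma=S\cap\{y_3=0\}$. Let $D\subset\mathbb C$ be the open unit disk, $D_+$ its upper half, and $Q$ its open first quadrant.

\subsection{The balancing equation}
Map the positive octant of $S$ conformally onto $Q$, sending $(b,0,0)$, $(0,0,d)$, $(0,c,0)$ to $0$, $1$, $i$. By reflection, we obtain a conformal coordinate $z\colon S\to\mathbb C\cup\{\infty\}$ in which $\Gamma$ is the real axis. Write $\g=e^{2\omega}\g_0$, where $\g_0=4|\dd z|^2/(1+|z|^2)^2$, and parametrize $\Gamma$ by $z=\tan\frac\theta2$. Along $\Gamma$, the function $\omega(\theta)$ is real analytic, even, and $\pi$-periodic.

We shall see in \eqref{eq:X} that the force on the $n$-th neck, in a chain of equal necks placed at $\theta_n=\varphi_n+n\pi$, is
\begin{equation}\label{eq:force}
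\mathfrak F_n(\varphi):=J(\varphi_{n+1}-\varphi_n)+J(\varphi_{n-1}-\varphi_n)+\omega'(\varphi_n),\qquad J(t):=\tfrac12\tan\tfrac t2 .
\end{equation}
Here, consecutive terms of $\varphi$ differ by less than $\pi$. Let $\sigma(z)$ be the arclength of $\Gamma$, and set
\[
T(z):=\frac{z-1}{z+1},\qquad w(z):=-1-z\,\frac{\sigma''(z)}{\sigma'(z)}=T(z^2)-\omega'(\theta)\sin\theta .
\]
Note that $\Re T(z)=(|z|^2-1)/|1+z|^2$, that $w$ is even, and that $w(1/z)=-w(z)$. In terms of $z_n=\tan\frac{\varphi_n}2$, formula \eqref{eq:force} becomes
\begin{equation}\label{eq:forcez}
2\sin\varphi_n\;\mathfrak F_n(\varphi)=T(z_nz_{n+1})+T(z_nz_{n-1})-2w(z_n).
\end{equation}

\subsection{Elliptic coordinates}
Assume for now that $b>c>d$. The Schwarz--Christoffel integral
\[
\zeta=u+iv=\frac12\int_{c^2}^{\lambda}\sqrt{\frac{t}{(b^2-t)(t-c^2)(t-d^2)}}\;\dd t
\]
maps the half-plane $\Im\lambda>0$ conformally onto a polygon
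\[
\Pi=\big((0,K)\times(0,K')\big)\cup\big((K-\tfrac\pi2,K)\times[K',+\infty)\big),\qquad K>\tfrac\pi2 .
\]
The points $\lambda=c^2,b^2,0,d^2$ go to the vertices $0$, $K$, $\zeta_0:=K-\frac\pi2+iK'$, and $iK'$, respectively. Let $\lambda(\zeta)$ be the inverse map. In Jacobi's elliptic coordinates \cite[\S3.5]{klingenberg}, the positive octant of $S$ is the rectangle $[0,K]\times[0,K']$, and
\[
\g=\big(\lambda(u)-\lambda(iv)\big)(\dd u^2+\dd v^2).
\]
The corners $0$, $K$, $K+iK'$, $iK'$ correspond to $z=r_0,1,i,0$, where $r_0\in(0,1)$ is an umbilic. By reflection, $z(\zeta)$ maps $R:=(0,K)\times(0,2K')$ conformally onto $D_+$. The side $u=0$ goes to $[-r_0,r_0]$, the side $u=K$ goes to the unit semicircle, and
\begin{equation}\label{eq:zzeta}
z_\zeta^2=\gamma^2(z^2-r_0^2)(1-r_0^2z^2)\quad\text{for some }\gamma>0 .
\end{equation}

Define $V:=z(\Pi\cap R)$ and $ir_1:=z(\zeta_0)$. Then $V$ is a Jordan domain with $Q\subset V\subset D_+$. In counterclockwise order, $\partial V$ consists of:
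\begin{itemize}
\item the segment $[0,1]$, and the unit semicircle;
\item the \emph{top}, which is the image of $v=2K'$, a segment of the negative real axis;
\item the \emph{wall}, which is the image of $u=K-\frac\pi2$ and ends at $ir_1$;
\item the \emph{shelf} $[0,ir_1]$.
\end{itemize}
Since $\dd\sigma^2=(\lambda-c^2)\,\dd\zeta^2$ along $\Gamma$, the function $w$ extends holomorphically to $V$ as
\begin{equation}\label{eq:w}
w=-1-\frac{z}{z_\zeta}\Big(\frac\Lambda2-\frac{z_{\zeta\zeta}}{z_\zeta}\Big),\qquad \Lambda:=\frac{\lambda_\zeta}{\lambda-c^2},\qquad \Lambda^2=-4\,\frac{\lambda-b^2}{\lambda-c^2}\cdot\frac{\lambda-d^2}{\lambda}.
\end{equation}

\begin{remark}\label{rem:rev}
Translate $\zeta$ so that the point with $z=i$ is the origin. Then these formulas have limits as $c\searrow d$ and as $c\nearrow b$, and $V$ and $w$ depend continuously on $c\in[d,b]$. If $c=d$, then $r_0=0$ and the left side of $R$ is at infinity. If $c=b$, then $r_0=1$, the horizontal sides of $R$ are at infinity, and the top reduces to the point $-1$. We include these two cases from now on, and indicate the two places where they need an additional argument.
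\end{remark}

\begin{lemma}\label{lem:Lambda}
We have $\Re\Lambda>0>\Im\Lambda$ in $\Pi$. Away from the vertices, $\Lambda$ is positive on the horizontal sides of $\Pi$, and $i\Lambda$ is positive on the vertical sides. Near $\zeta_0$, $|\Lambda|$ is comparable to $|\zeta-\zeta_0|^{-1/3}$.
\end{lemma}

\begin{proof}
The arguments of the two fractions in the formula for $\Lambda^2$ are the angles under which the disjoint intervals $(c^2,b^2)$ and $(0,d^2)$ are seen from $\lambda$. Their sum is in $(0,\pi)$, so $\Im\Lambda^2<0$ in $\Pi$. As $\Lambda>0$ on the base of $\Pi$, this gives the first claim. The others follow from the sign of $\Lambda^2$ for real $\lambda$, and from $|\zeta-\zeta_0|\sim\mathrm{const}\cdot|\lambda|^{3/2}$.
\end{proof}

On the semicircle, $z_\zeta/z>0$ and $\Re(z_{\zeta\zeta}/z_\zeta)=z_\zeta/z$. Hence, $w$ is purely imaginary there, and we write $w(e^{iq})=i\eta(q)$.

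\begin{lemma}\label{lem:pick}
We have $w(z)=-1+\varkappa z^2+O(z^4)$ with $\varkappa>2$. Moreover, $\omega''(0)<0$, $\omega'<0$ on $(0,\frac\pi2)$, and $0<\arctan\eta(q)<q$ for $0<q\leq\frac\pi2$.
\end{lemma}

\begin{proof}
On the segment $(0,i]$, we have $z/z_\zeta>0$ and $z_{\zeta\zeta}/z_\zeta\in\R$. By \eqref{eq:w} and Lemma~\ref{lem:Lambda}, $w$ is real on the shelf, and $\Im w>0$ on $(ir_1,i]$. In particular, $\eta(\frac\pi2)>0$. By reflection, $w|_Q$ extends to a holomorphic function of $z^2$ on the Riemann sphere minus the slit $[-r_1^{-2},-r_1^2]$. Its boundary values from above are integrable and have positive imaginary part. Since $w(\infty)=1$ and $w(0)=-1$, Cauchy's formula gives $w(z)=\int T(z^2/t)\,\dd\mu(t)$, where $\mu$ is an absolutely continuous probability measure on $[r_1^2,r_1^{-2}]$. Averaging with $-w(1/z)$, we obtain
\[
w(z)=\int\frac{z^2-z^{-2}}{z^2+z^{-2}+t+t^{-1}}\,\dd\mu(t).
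\]
Replacing $t+t^{-1}$ by the smaller number $2$ turns the integrand into $T(z^2)$. Thus, $\varkappa=\int(t+t^{-1})\,\dd\mu>2$, we have $w(z)>T(z^2)$ on $(0,1)$, and $0<\eta(q)<\tan q$ on $(0,\frac\pi2)$. The claims on $\omega$ follow from $\omega'(\theta)\sin\theta=T(z^2)-w(z)$.
\end{proof}

\section{Splitting of the separatrices}\label{sec:split}

The solutions of $\mathfrak F_n=0$ that tend to $0$ as $n\to-\infty$ should satisfy $z_{n-1}=h(z_n)$ for some function $h$. We construct $h$ as a holomorphic self-map of $D$.

\subsection{The unstable manifold}
Let $\mathcal H$ be the set of odd holomorphic maps $f\colon D\to D$ that are real on $(-1,1)$ and satisfy $\Im f\geq0$ on $D_+$. It is convex, and compact under locally uniform convergence. For $f\in\mathcal H$, set
\[
Y_f(z,p):=\frac{p}{1+zp}+\frac{f(z)}{1+zf(z)}-\frac{1+w(z)}{z}=\frac{T(zp)+T(zf(z))-2w(z)}{2z}.
\]
Solving $Y_f(z,p)=0$ for $p$ defines a meromorphic function $p=G_f(z)$ on a neighborhood of $V\cup[0,1)\cup[0,ir_1)$. By \eqref{eq:w},
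\begin{equation}\label{eq:Z}
z_\zeta Y_f(z,p)=\Phi(\zeta,p)+\Phi(\zeta,f(z))+\frac\Lambda2,\qquad \Phi(\zeta,p):=\frac{z_\zeta\,p}{1+zp}-\frac{z_{\zeta\zeta}}{2z_\zeta}.
\end{equation}

\begin{lemma}\label{lem:Phi}
If $|p|<1$ and $\Im p\geq0$, then $\Re\Phi(\zeta,p)<0$ for all $\zeta\in R$, and also on the side $u=K$.
\end{lemma}

\begin{proof}
On the side $u=K$, we have $\Re\Phi=\frac12|z_\zeta|\Re T(zp)<0$. On the side $u=0$, both $z_\zeta=i|z_\zeta|$ and $z_{\zeta\zeta}/z_\zeta$ are imaginary, so $\Re\Phi=-|z_\zeta|\Im p/|1+zp|^2\leq0$. On the horizontal sides, $z_\zeta/z>0$ and $r_0^2<z^2\leq1$, so \eqref{eq:zzeta} gives
\[
\frac{z_{\zeta\zeta}}{z_\zeta}=\frac{z_\zeta}{z}\Big(\frac{z^2}{z^2-r_0^2}-\frac{r_0^2z^2}{1-r_0^2z^2}\Big)\geq\frac{z_\zeta}z .
\]
Hence, $\Re\Phi\leq\frac12|z_\zeta/z|\Re T(zp)<0$ there. Near the corner $\zeta=0$, we have $\Phi=-1/2\zeta+O(1)$, so $\Re\Phi$ is bounded from above; likewise near $2iK'$. Now apply the maximum principle. If $c\in\{b,d\}$, pass to the limit before applying the strong maximum principle.
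\end{proof}

\begin{lemma}\label{lem:signs}
Let $f\in\mathcal H$, and let $p\in\overline Q$ with $\Im p>0$. At points $z\in\partial V\cap D$ other than $ir_1$, the following hold:
\begin{enumerate}[\rm (a)]
\item $\Im Y_f(z,p)>0$ on $[0,1)$;
\item $\Im\big(z_\zeta Y_f(z,p)\big)<0$ on the top;
\item $\Re\big(z_\zeta Y_f(z,p)\big)<0$ on the wall;
\item $\Im\big(z_\zeta Y_f(z,p)\big)$ is a positive multiple of $\Re p$ on the shelf, for $z\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For real $z$, the number $f(z)$ is real, and $\Im\frac p{1+zp}=\Im p/|1+zp|^2$. This gives (a). It also gives (b), because on the top $z_\zeta<0$, $z_{\zeta\zeta}$ is real, and $\Im\Lambda<0$. Item (c) follows from \eqref{eq:Z} and Lemmas~\ref{lem:Lambda} and~\ref{lem:Phi}. On the shelf, $z$, $f(z)$, and $z_\zeta=i|z_\zeta|$ are imaginary and $w$ is real, so $\Im(z_\zeta Y_f)=|z_\zeta|\Re p/|1+zp|^2$.
\end{proof}

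Call $f\in\mathcal H$ \emph{admissible} if, for every $p\in Q$, the function $Y_f(\cdot,p)$ has exactly one zero $\hat f(p)$ in $V$, and this zero is simple. Equivalently, $G_f|_V$ takes each value in $Q$ exactly once.

\begin{lemma}\label{lem:count}
If $b>c>d$, then every $f\in\mathcal H$ is admissible.
\end{lemma}

\begin{proof}
We apply the argument principle to $Z=z_\zeta Y_f(z,p)$. The contour is $\partial V$, with small indentations around $r_0$ and $ir_1$, and with the semicircle replaced by the image of a nearby segment $u=\mathrm{const}<K$. On this segment $\Re Z<0$, by Lemma~\ref{lem:Phi} and because $\Re\Lambda=0$ on $u=K$. Along $[0,1)$ and the indentation at $r_0$, we have $\arg Y_f\in(0,\pi)$, while $\arg z_\zeta\in[0,\frac\pi2]$ up to an arbitrarily small error. Together with Lemma~\ref{lem:signs}, this shows that $Z\notin[0,+\infty)$ on the entire contour, except along the indentation at $ir_1$.

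On that indentation, $Z=\frac\Lambda2+O(1)$ and $|\Lambda|$ is large. By Lemmas~\ref{lem:Lambda} and~\ref{lem:signs}, as we go from the wall to the shelf, a continuous branch of $\arg Z$ goes from slightly below $-\frac\pi2$ to slightly above $0$. Along the rest of the contour, $\arg Z$ stays in $(0,2\pi)$, so it ends slightly below $\frac{3\pi}2$. The winding number is therefore $1$.
\end{proof}

\begin{lemma}\label{lem:reflect}
If $f$ is admissible, then $\hat f$ extends to an element of $\mathcal H$, which maps $(0,1)$ into $[0,1)$, and $(0,i)$ into the shelf. Moreover, if $p\in(0,1)$ is not a critical value of $G_f$, and $Y_f(\cdot,p)$ changes sign from positive to negative at $x\in(0,1)$, then $x=\hat f(p)$.
\end{lemma}

\begin{proof}
The map $\hat f\colon Q\to V$ is holomorphic. At a sign change $x$ as in the statement, $G_f'(x)>0$. Thus, the local inverse of $G_f$ at $x$ maps the points of $Q$ near $p$ into $V$, and so agrees with $\hat f$. Such a sign change exists, because $Y_f(0,p)=p>0$, while $2xY_f(x,p)\leq T(xp)-2w(x)\to T(p)<0$ as $x\nearrow1$.

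Similarly, for $s\in(0,1)$, the real function $y\mapsto Y_f(iy,is)/i$ equals $s$ at $y=0$, and tends to $-\infty$ as $y\nearrow r_1$, by \eqref{eq:Z}. Therefore, with countably many exceptions, the bounded function $\hat f$ has boundary values in $(0,1)$ along $(0,1)$, and in the shelf along $(0,i)$. Schwarz reflection in both axes extends it to an element of $\mathcal H$.
\end{proof}

\begin{proposition}\label{prop:h}
There is an admissible $h\in\mathcal H$ with $\hat h=h$. It extends holomorphically to a neighborhood of $1$, and satisfies $0<h'(0)<1$, as well as $0<h(p)<p$ and $h'(p)>0$ for all $p\in(0,1]$.
\end{proposition}

\begin{proof}
If $b>c>d$, the map $f\mapsto\hat f$ is continuous on $\mathcal H$, by the theorems of Hurwitz and Vitali. It has a fixed point $h$, by the Schauder--Tychonoff Theorem. Expanding $Y_h(h(p),p)=0$ at $p=0$ gives $h'(0)(\varkappa-h'(0))=1$, so $0<h'(0)<1$. If $c\in\{b,d\}$, let $h$ be a limit of such fixed points. It satisfies the same equation for $h'(0)$, so it is an open map, and hence $h(Q)\subset V$. By Hurwitz's Theorem, $h$ is admissible and $\hat h=h$.

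Write $G=G_h$. Since $G\circ h$ is the identity on $[0,1)$, we have $h'>0$ there, and $h(p)<p$ by the Schwarz Lemma. By \eqref{eq:forcez}, the angles $\varphi_{-n}=2\arctan h^n(p)$ satisfy $\mathfrak F_{-n}=0$ for $n\geq1$, where $h^n$ denotes the $n$-th iterate. As $\omega'<0$ on $(0,\frac\pi2)$, it follows that $\varphi_0-\varphi_{-1}>\varphi_{-1}-\varphi_{-2}>0$. Let $x_1=\lim_{p\nearrow1}h(p)$. If $x_1=1$, then iterating $h^{-1}$ would produce an infinite increasing sequence in $(0,\frac\pi2)$ with increasing increments, which is absurd. Thus, $x_1<1$ and $G(x_1)=1$.

It remains to show that $G'(x_1)\neq0$. If $G-1$ vanished to order at least $3$ at $x_1$, then $G|_V$ would take some value in $Q$ twice. If it vanished to order $2$, then $G(x)<1$ for some $x$ slightly larger than $x_1$. For noncritical $p\in(G(x),1)$, the function $Y_h(\cdot,p)$ would be positive at $x$, and would then change sign in $(x,1)$. This contradicts Lemma~\ref{lem:reflect}, because $h(p)<x_1$.
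\end{proof}

\subsection{There is no saddle connection}
For real $z$ near $1$, consider the increasing sequence
\begin{equation}\label{eq:kink}
z_{-n}=h^n(z),\qquad z_n=1/h^n(1/z),\qquad n\geq0 .
\end{equation}
The corresponding angles tend to $0$ and $\pi$ as $n\to\mp\infty$. They satisfy $\mathfrak F_n=0$ for $n<0$, and also for $n>0$, by the symmetry $\varphi\mapsto\pi-\varphi$. By \eqref{eq:forcez}, the remaining force $\mathfrak F_0$ is a positive multiple of
\[
\mathcal D(z):=W(z)-W(1/z)-2w(z),\qquad\text{where }W(z):=T(z\,h(z)).
\]

\begin{theorem}\label{thm:split}
The function $\mathcal D$ does not vanish identically near $z=1$.
\end{theorem}

\begin{proof}
Suppose it does. Let $\psi\in(0,\frac\pi2]$ be the largest number such that $h$ extends holomorphically across the arc $\{e^{iq}:0\leq q<\psi\}$, with $|h|<1$ on this arc. The same holds on its mirror images in the two axes. The identity $\mathcal D=0$ continues along the arc, where it reads $\Im W(e^{iq})=\eta(q)$. So we may choose $p_j\in Q$ such that
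\[
p_j\to p_*:=e^{i\psi},\qquad \Im W(p_j)\to\eta(\psi),\qquad h(p_j)\to z_*\in\overline V .
\]
The equation $Y_h(h(p_j),p_j)=0$ says that
\begin{equation}\label{eq:WW}
W(p_j)+W(h(p_j))=2w(h(p_j)).
\end{equation}

First, suppose that $|z_*|=1$. If $b=c$, then $z_*\neq-1$. Indeed, in this case $|w(z)|\to\infty$ as $z\to-1$ in $V$, by \eqref{eq:zzeta} and \eqref{eq:w}. On the other hand, the left-hand side of \eqref{eq:WW} would remain bounded, as $p_*\neq1$ and $W$ is holomorphic at $-1$. Hence, in all cases, $w$ is continuous and purely imaginary at $z_*$.

Both terms on the left of \eqref{eq:WW} have negative real part, so both real parts tend to $0$. For the second term, this forces $|h(h(p_j))|\to1$, and therefore $\arg z_*\in[\psi,\pi-\psi]$. For the first term, it gives $W(p_j)\to i\eta(\psi)$, that is, $p_*z_*=e^{2i\arctan\eta(\psi)}$. But $\arg(p_*z_*)\in[2\psi,\pi]$, whereas $0<2\arctan\eta(\psi)<2\psi$ by Lemma~\ref{lem:pick}. This is a contradiction.

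Now suppose that $|z_*|<1$. Then \eqref{eq:WW} remains bounded, so $z_*\neq ir_1$ and $Y_h(z_*,p_*)=0$. By Lemma~\ref{lem:signs}, either $z_*\in V$, or else $p_*=i$ and $z_*$ is on the shelf. In the latter case, $W(p_j)$ has the real limit $T(iz_*)$, contradicting $\eta(\frac\pi2)>0$. Thus, $z_*\in V$ and $G_h(z_*)=p_*$. Since $G_h|_V$ takes each value in $Q$ only once, $G_h'(z_*)\neq0$. The local inverse of $G_h$ then extends $h$ across $p_*$, with values in $V$. If $\psi<\frac\pi2$, this contradicts the maximality of $\psi$. If $\psi=\frac\pi2$, it contradicts the fact that $h$ maps $(0,i)$ into the shelf.
\end{proof}

\section{Trapping regions for the necks}\label{sec:trap}

We now turn Theorem~\ref{thm:split} into a statement that is stable under perturbations of each force, however long the chain is.

\begin{lemma}\label{lem:front}
For all sufficiently small $\varepsilon>0$, there are $n_0\in\mathbb N$ and a sequence $\overline\varphi\colon\Z\to(0,\pi+2\varepsilon]$, equal to $\varepsilon$ for $n\leq-n_0$ and to $\pi+\varepsilon$ for $n\geq n_0$, such that $|\overline\varphi_{n+1}-\overline\varphi_n|<\pi$ and $\mathfrak F_n(\overline\varphi)<0$ for all $n\in\Z$.
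\end{lemma}

\begin{proof}
Since $\mathcal D(1/z)=-\mathcal D(z)$, Theorem~\ref{thm:split} gives a real $z$ near $1$ with $\mathcal D(z)<0$. Let $\varphi^0$ be the sequence of angles given by \eqref{eq:kink}. Let $\mathcal L$ be the linearization of $\mathfrak F$ at $\varphi^0$, a three-term recurrence with positive off-diagonal coefficients.

We claim that there are $c_0>0$ and a sequence $u$ with $u_0=0$, $\lim_{|n|\to\infty}u_n=1$, and $(\mathcal Lu)_n\leq-c_0$ for all $n\neq0$. Set $u_n=1$ for very negative $n$, where $\omega''(\varphi^0_n)\leq-c_0:=\frac12\omega''(0)$. Then solve $(\mathcal Lu)_n=-c_0$ recursively until $u_0$ is determined. The derivative of $(\varphi^0_n)_{n\leq0}$ with respect to $z$ is annihilated by $\mathcal L$ at all $n<0$, is nonzero at $n=0$, and tends to $0$. Adding a multiple of it, we arrange that $u_0=0$. The half-line $n\geq0$ is treated in the same way.

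For small $\varepsilon$, the sequence $\varphi^0+\varepsilon u$ takes values in $(0,\pi+2\varepsilon]$, and $\sup_n\mathfrak F_n(\varphi^0+\varepsilon u)<0$. Replace it with its limiting values for $|n|\geq n_0$, where $n_0$ is large.
\end{proof}

Fix such an $\varepsilon<\frac1{10}$, so small that the points of $\Gamma$ with $\theta$ within $\varepsilon$ of $\pi\Z$ are within distance $b/10$ of a tip. Set $L=4n_0+2$, and define $k$ and $i_j$ in terms of $m$ as in Theorem~\ref{thmB}.

\begin{proposition}\label{prop:trap}
There is $\delta>0$ such that, for every large $m$ and every $\mathbf w\in\{0,1\}^k$, there is a nonempty compact convex set $\mathcal P\subset\R^{m-1}$ whose elements $\varphi$ have the following properties:
\begin{enumerate}[\rm (i)]
\item $|\varphi_{i+1}-\varphi_i|\leq\pi-\delta$ for all $i$;
\item each $\varphi_{i_j}$ is within $\varepsilon$ of $0$ or $\pi$, and $\varphi_{i_{j-1}}$ and $\varphi_{i_j}$ are near the same value if and only if $\mathbf w_j=0$;
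\item let $r_i^\pm$ be weights in $[\frac13,3]$, except that $r_1^-=r_{m-1}^+=0$, with $|r_i^\pm-1|\leq\delta$ for $i_0\leq i\leq i_k$, and let $X\in\R^{m-1}$ satisfy
\[
\big|X_i-r_i^+J(\varphi_{i+1}-\varphi_i)-r_i^-J(\varphi_{i-1}-\varphi_i)-\omega'(\varphi_i)\big|\leq\delta\quad\text{for all }i;
\]
if $\varphi$ is the point of $\mathcal P$ nearest to $\varphi+X$, then $X=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $\underline\varphi_n=\pi-\overline\varphi_{2n_0-n}$. Then $-2\varepsilon\leq\underline\varphi<\overline\varphi$ and $\mathfrak F_n(\underline\varphi)>0$ for all $n$. On the interval $[-n_0-1,3n_0+1]$, which has length $L$, the pair of barriers $(\underline\varphi,\overline\varphi)$ passes from $(-\varepsilon,\varepsilon)$ to $(\pi-\varepsilon,\pi+\varepsilon)$. It is constant on the first two and on the last two indices. Read backwards, it makes the opposite transition. The constant pairs $(-\varepsilon,\varepsilon)$ and $(\pi-\varepsilon,\pi+\varepsilon)$ have forces of the same signs, \emph{for any weights}, since $J(0)=0$.

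Concatenate these pieces as follows. Start with $(-\varepsilon,\varepsilon)$ for $i\leq i_0$. On $[i_{j-1},i_j]$, stay constant if $\mathbf w_j=0$, and make a transition if $\mathbf w_j=1$. Stay constant for $i\geq i_k$. Keeping the same notation for the resulting barriers, define
\[
\mathcal P=\{\varphi:\ \underline\varphi_i\leq\varphi_i\leq\overline\varphi_i,\ \ |\varphi_{i+1}-\varphi_i|\leq\pi-\delta_0\ \text{ for all }i\}.
\]
Here $\delta_0\in(0,\frac12)$ is small, so that $\overline\varphi\in\mathcal P$. Items (i) and (ii) hold if $\delta\leq\delta_0$.

We check that $X$ points strictly inward along each face of $\mathcal P$ that contains $\varphi$. If $\varphi_i=\overline\varphi_i$, then the weighted force at $\varphi$ is at most that at $\overline\varphi$, as $J$ is increasing. Hence $X_i<0$, provided $\delta$ is small. Likewise, $X_i>0$ if $\varphi_i=\underline\varphi_i$. Suppose that $\varphi_{i+1}-\varphi_i=\pi-\delta_0$. All entries of $\varphi$ lie in $[-2\varepsilon,\pi+2\varepsilon]$, so the two adjacent increments are at most $\delta_0+4\varepsilon<1$. Therefore,
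\[
X_{i+1}-X_i\leq6J(1)-\tfrac23J(\pi-\delta_0)+2\max|\omega'|+2\delta<0
\]
if $\delta_0$ is small. The opposite face is analogous.

If $\varphi$ is the point of $\mathcal P$ nearest to $\varphi+X$, then $X$ is a nonnegative combination of the outer normals to these faces. Pairing with $X$ gives $|X|^2\leq0$.
\end{proof}

\section{Stacks of spheres}\label{sec:glue}

Let $\kappa>0$ and $m=\lfloor\kappa a\rfloor$. Fix a word $\mathbf w$, and let $\mathcal P$ be as in Proposition~\ref{prop:trap}. From now on, $C$ and $O(\cdot)$ denote bounds that do not depend on $\kappa$, $a$, $\mathbf w$, the index $i$, or the parameters below. By $o(1)$ we mean a quantity that is arbitrarily small, uniformly in $\mathbf w$, $i$, and the parameters, if $\kappa$ is small and $a$ is large in terms of $\kappa$. All surfaces and functions are invariant under the reflection $y_3\mapsto-y_3$.

\subsection{Coordinates and parameters}
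Parametrize the middle of $E(a,b,c,d)$ by
\[
S\times\big[-\tfrac a2,\tfrac a2\big]\ni(y,t)\longmapsto\Big(x_1,\sqrt{1-x_1^2/a^2}\;y\Big),\qquad x_1=t\Big(1+\frac{|y|^2}{2a^2}\Big).
\]
With this choice of $x_1$, the mixed terms $\pm2ta^{-2}\,\dd t\,\langle y,\dd y\rangle$ cancel, and the metric is
\begin{equation}\label{eq:metric}
\g_a=\dd t^2+f(t)^2\g+O(a^{-2}),\qquad f(t):=\sqrt{1-t^2/a^2},
\end{equation}
where the error is bounded in every $C^l$-norm. Set
\[
s_i=\sin\frac{\pi i}m,\qquad\lambda_m=2-2\cos\frac\pi m,\qquad\ell_*=\frac{\pi a^2\lambda_m}{2|S|},
\]
so that $\ell_*$ is comparable to $\kappa^{-2}$. Given a constant $C_0\geq1$, to be fixed in Section~\ref{sec:main}, the parameters are as follows, for $1\leq i\leq m-1$:
\begin{itemize}
\item \emph{Positions.} Given $\varphi\in\mathcal P$, let $p_i\in\Gamma$ be the point with angle $\theta_i=\varphi_i+i\pi$.
\item \emph{Sizes.} Given $\tau$ with $\ell:=\log\frac1\tau\in[\frac12\ell_*,2\ell_*]$, and $n_i\in[\frac12,2]$, let $\tau_i=\tau n_is_i$ and $\ell_i=\log\frac1{\tau_i}$. Set $\tau_0=\tau_m=0$.
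\item \emph{Tilts.} These are numbers $\alpha_i\in[-C_0,C_0]$.
\item \emph{Heights.} Given $\beta_i\in[-C_0,C_0]$, the neck heights $t_i$ satisfy
\[
t_i-t_{i-1}=\tau_{i-1}\ell_{i-1}+\tau_i\ell_i+\tau_i\beta_i,\qquad2\leq i\leq m-1.
\]
The sheet heights are $\bar t_i=t_i-\tau_i\ell_i$ for $i<m$, and $\bar t_m=t_{m-1}+\tau_{m-1}\ell_{m-1}$. We normalize them by $\sum_i\bar t_i=\beta_1m^2\tau\ell_*$.
\end{itemize}
The parameters range over a compact convex set. Consecutive neck sizes are comparable, and consecutive points $p_i$ are a definite distance apart. Moreover, $|t_i|\leq Cm\tau\ell_*$, and $\tau$ is bounded from below in terms of $\kappa$. Thus, at all heights that we use,
\begin{equation}\label{eq:small}
f=1+o(1),\qquad|f'|\leq C\frac\tau m\leq C\tau_i,\qquad a^{-2}=o\Big(\frac\tau m\Big),\qquad a^{-2}=o(\tau_i^{3/2}).
\end{equation}

\subsection{The initial surface}
Let $\xi_i=\xi_i^1+\sqrt{-1}\,\xi_i^2$ be the real M\"obius function of $z$ that vanishes at $p_i$, increases with $\theta$, and satisfies $f(t_i)^2\g=(1+O(|\xi_i|^2))|\dd\xi_i|^2$. Let $\chi_i$ be a cutoff function of $|\xi_i|$ at a small fixed radius, equal to $1$ near $p_i$, such that $\chi_{i-1}$ and $\chi_i$ have disjoint supports.

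Write $\Delta$ for the Laplacian of $\g$, and fix a solution of $\Delta\varpi=\frac12e^{-2\omega}-2\pi/|S|$. Set
\[
\mathsf G_p(y)=\log|y-p|_0+\varpi(y),
\]
where $|\cdot|_0$ is the chordal distance of $\g_0$. Then $\Delta\mathsf G_p=-2\pi/|S|$ away from $p$, and $\mathsf G_{p_i}-\log|\xi_i|$ is smooth at $p_i$.

In the coordinates $(\xi_i,t)$, let $\mathcal C_i$ be the Euclidean catenoid with center $(0,t_i)$ and waist radius $\tau_i$, rotated about the $\xi_i^2$-direction so that its ends have slope $\tau_i\alpha_i$. Where $|\xi_i|$ is comparable to $\tau_i^{1/2}$, these ends are graphs of functions that differ by $O(\tau_i^2)$ from
\[
c_i^\pm:=t_i\pm\tau_i\log\frac{2|\xi_i|}{\tau_i}+\tau_i\alpha_i\xi_i^1 .
\]
Here and below, pointwise bounds include the corresponding scale-invariant bounds on derivatives.

For $1\leq i\leq m$, let $U_i=\tau_{i-1}\mathsf G_{p_{i-1}}-\tau_i\mathsf G_{p_i}+\mathrm{const}$. The constant is chosen so that $U_i-c_{i-1}^+$ vanishes at $p_{i-1}$ if $i\geq2$, and so that $U_1-c_1^-$ vanishes at $p_1$. Define
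\[
u_i=U_i+\mathring B_i\,\chi_i+\mathring B_i^-\chi_i\xi_i^1+\mathring B_{i-1}^+\chi_{i-1}\xi_{i-1}^1,
\]
with the coefficients for which $u_i-c_i^-$ and $u_i-c_{i-1}^+$ vanish to second order at $p_i$ and $p_{i-1}$, respectively. Terms that refer to $p_0$ or $p_m$ are omitted, and $\mathring B_1=0$. Explicitly,
\begin{equation}\label{eq:B}
\begin{aligned}
\mathring B_i&=\tau_i(\beta_i+O(1)),\qquad2\leq i\leq m-1,\\
\mathring B_i^+&=\tau_i\alpha_i-\partial_{\xi_i^1}\big(U_{i+1}-\tau_i\log|\xi_i|\big)(p_i)=\tau_i(\alpha_i+O(1)),\\
\mathring B_i^-&=\tau_i\alpha_i-\partial_{\xi_i^1}\big(U_i+\tau_i\log|\xi_i|\big)(p_i)=\tau_i(\alpha_i+O(1)),
\end{aligned}
\end{equation}
where the three terms $O(1)$ are bounded independently of $C_0$.

The \emph{initial surface} $M$ is obtained by joining the part $|\xi_i|\leq\tau_i^{1/2}$ of each $\mathcal C_i$ to the parts $|\xi_i|\geq2\tau_i^{1/2}$ of the graphs of $u_i$ and $u_{i+1}$. In between, we interpolate with a cutoff function; the functions being interpolated differ by $O(\tau_i^2)$. The surface $M$ is a $2$-sphere, which the waists of the catenoids divide into pieces $M_1,\dots,M_m$. Let $\nu$ be its unit normal, and let $\epsilon_i=\pm1$ be the sign of $\dd t(\nu)$ on the graph of $u_i$.

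Let $\rho$ be a smooth function on $M$ equal to $|\xi_i|$ on the parts of $M_i\cup M_{i+1}$ where $\chi_i=1$, and comparable to $1$ elsewhere. Set $\hat\tau=\tau_{i-1}+\tau_i$ on $M_i$. In the metric $\rho^{-2}\g_a|_M$, the surface $M$ has uniformly bounded geometry. Using unit balls $B_q$ of this metric, define
\[
\|v\|_2=\sup_{q\in M}\frac{\|v\|_{C^{2,1/2}(B_q)}}{\hat\tau(q)\rho(q)^{3/2}},\qquad\|\psi\|_0=\sup_{q\in M}\frac{\|\psi\|_{C^{0,1/2}(B_q)}}{\hat\tau(q)\rho(q)^{-1/2}} .
\]
Let $\mathbf 1_i\geq0$ be a cutoff function supported in $M_i$, which passes from $0$ to $1$ across the interpolation annuli. The \emph{obstruction space} $\mathcal K$ consists of the functions given on each $M_i$ by
\[
\mathsf k=\epsilon_i\Big(A_i\mathbf 1_i+B_i\,\Delta\chi_i+B_i^-\Delta(\chi_i\xi_i^1)+B_{i-1}^+\Delta(\chi_{i-1}\xi_{i-1}^1)\Big),
\]
with the same omissions as above, and $B_1=0$. The norm $\|\mathsf k\|$ is the maximum, over all $i$, of the absolute values of these coefficients divided by $\tau_{i-1}+\tau_i$.

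\begin{lemma}\label{lem:H}
The mean curvature $H_M$ satisfies $\|H_M-\mathring{\mathsf k}\|_0=o(1)$, for some $\mathring{\mathsf k}\in\mathcal K$ whose coefficients other than $A_i$ are given by \eqref{eq:B}.
\end{lemma}

\begin{proof}
The error term in \eqref{eq:metric} changes $H_M$ by $O(a^{-2}/\rho)$. This has norm $o(1)$, by \eqref{eq:small} and because $\rho\geq\hat\tau/C$. So we may compute in the warped product.

Along the catenoidal part, the metric is $\dd t^2+e^{2\Omega}|\dd\xi_i|^2$, where $|\Omega|\leq C\rho^2$, $|\partial_\xi\Omega|\leq C\rho$, and $|\partial_t\Omega|\leq C\tau_i$. Also, $|\II|\leq C\tau_i/\rho^2$, and the horizontal part of the normal satisfies $|\nu^{\rm hor}|\leq C\tau_i/\rho$. As $\mathcal C_i$ is minimal for $\Omega=0$, we have
\[
H_M=O\big(|\Omega||\II|+|\partial_\xi\Omega||\nu^{\rm hor}|+|\partial_t\Omega|\big)=O(\tau_i).
\]
Elsewhere, $M_i$ is the graph of a function $u$ with $|\nabla u|\leq C\hat\tau/\rho$, and
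\[
\epsilon_iH_M=f(u)^{-2}\Delta u-2\frac{f'(u)}{f(u)}+O\big(|\nabla u|^2(|\nabla^2u|+|f'|)\big).
\]
The last term is $O(\hat\tau^3/\rho^4)$, so its norm is $O(\hat\tau^{1/4})$. On the interpolation annuli, $\Delta u=O(\hat\tau)$, because $c_i^\pm$ is harmonic. Outside them, $\Delta u=\Delta u_i=O(\hat\tau)$ is a constant plus the terms with coefficients \eqref{eq:B}, and $-2f'/f=2\bar t_i/a^2+o(\hat\tau)$. It remains to note that a function of size $O(\hat\tau)$ has norm $O(\hat\tau^{1/4})$ on the region $\rho\leq C\hat\tau^{1/2}$.
\end{proof}

\subsection{Solving modulo obstructions}
Let $L_M=\Delta_M+|\II|^2+\Ric(\nu,\nu)$ be the Jacobi operator of $M$.

\begin{lemma}\label{lem:linear}
There is a linear map $\psi\mapsto(v,\mathsf k)$, with $\mathsf k\in\mathcal K$, such that $L_Mv=\psi+\mathsf k$ and $\|v\|_2+\|\mathsf k\|\leq C\|\psi\|_0$.
\end{lemma}

\begin{proof}
We first solve two model problems, and then patch the solutions.

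\emph{Catenoids.} In the usual conformal coordinates $(s,\vartheta)$, the Jacobi equation on the unit catenoid is
\[
(\partial_s^2+\partial_\vartheta^2+2\operatorname{sech}^2s)\,v=\phi .
\]
Suppose that $\phi=O(\cosh^\gamma s)$, where $1<\gamma<2$. For the Fourier modes $0$ and $\pm1$, solve with zero Cauchy data at $s=0$. The variation of constants kernels are $O(e^{|s-s'|})$, so the solution is $O(\cosh^\gamma s)$.

For the sum of the other modes, solve Dirichlet problems on $|s|\leq s_0$. Wherever it is positive, $e(s)=\|v(s,\cdot)\|_{L^2}$ satisfies $e''\geq(4-2\operatorname{sech}^2s)e-\|\phi(s,\cdot)\|_{L^2}$. On the other hand,
\[
(\cosh^\gamma s)''-(4-2\operatorname{sech}^2s)\cosh^\gamma s\leq(\gamma-2)\cosh^\gamma s .
\]
The maximum principle gives $e=O(\cosh^\gamma s)$, and we let $s_0\to\infty$. The limit is unique, by the same barrier with a larger $\gamma$. After scaling and applying Schauder estimates, we obtain a single right inverse on $\mathcal C_j$ that is bounded from the weight $\rho^{\gamma-2}$ to the weight $\rho^\gamma$, for both $\gamma=\frac54$ and $\gamma=\frac32$.

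\emph{Sheets.} Regard $\mathbf 1_i\psi$ as a function on $S$. Add the multiple of $\mathbf 1_i$ that makes its integral vanish, and solve the Poisson equation. Since the datum is $O(\hat\tau\rho^{-1/2}\|\psi\|_0)$, the solution is an affine function plus $O(\hat\tau\rho^{3/2}\|\psi\|_0)$ at each of $p_{i-1}$ and $p_i$. Subtract a constant and multiples of $\chi_i$, $\chi_i\xi_i^1$, and $\chi_{i-1}\xi_{i-1}^1$, as in the definition of $u_i$, to remove these affine parts. We obtain $v_i$ and $\mathsf k_i\in\mathcal K$ with $\Delta v_i=\mathbf 1_i\psi+\mathsf k_i$, which satisfy the required bounds.

\emph{Patching.} The function $\psi-\sum_i\mathbf 1_i\psi$ is a sum of terms supported in the regions $\rho\leq2\tau_j^{1/2}$ of the necks. Let $v_j'$ be the corresponding solutions on $\mathcal C_j$. Cut off $v_j'$ outside $\rho\approx\tau_j^{1/4}$, and cut off $v_i$ inside $\rho\approx\hat\tau^{3/4}$. Transplant them to $M$, using vertical projection on the graphical parts, and add them.

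On the supports of these functions, $\rho^2L_M$ differs from $\rho^2$ times the respective model operator by $o(1)$, in the scale-invariant sense. The bound with $\gamma=\frac54$ gives $|v_j'|\leq C\tau_j^{9/8}\rho^{5/4}\|\psi\|_0$, so cutting off $v_j'$ causes an error of norm $O(\tau_j^{1/16}\|\psi\|_0)$. Near each neck, $v_i$ is harmonic on the disk where $\mathbf 1_i=0$, and vanishes to second order at its center. Hence, $|v_i|\leq C\hat\tau^{3/4}\rho^2\|\psi\|_0$ there, and cutting off $v_i$ causes an error of norm $O(\hat\tau^{1/8}\|\psi\|_0)$. At most two of the supports meet at any point. So the total error has norm $o(1)\|\psi\|_0$, and a Neumann series removes it.
\end{proof}

\begin{proposition}\label{prop:solve}
For every value of the parameters, there is a function $v$ with $\|v\|_2=o(1)$ whose normal graph $\Sigma$ over $M$ is an embedded $2$-sphere with mean curvature $\mathsf k\in\mathcal K$, where $\|\mathsf k-\mathring{\mathsf k}\|=o(1)$. The surface $\Sigma$, in the $C^2$-topology, and the coefficients of $\mathsf k$ depend continuously on the parameters.
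\end{proposition}

\begin{proof}
The normal graph of $v$ has mean curvature $H_M+L_Mv+\mathcal Q(v)$. Rescaling by $\rho^{-1}$ turns $v$ into a function of size $\hat\tau\rho^{1/2}\|v\|_2$ on a surface of bounded geometry. Therefore, on the unit ball of $\|\cdot\|_2$,
\[
\|\mathcal Q(v)-\mathcal Q(v')\|_0\leq C\sup(\hat\tau\rho^{1/2})\,\|v-v'\|_2=o(1)\,\|v-v'\|_2 .
\]
Applying Lemma~\ref{lem:linear} to $\psi=\mathring{\mathsf k}-H_M-\mathcal Q(v)$ thus defines a contraction. Its fixed point has the stated bounds, by Lemma~\ref{lem:H}. The solutions of the model problems and the fixed point are all uniquely determined, so continuity follows from the Arzel\`a--Ascoli Theorem.

To check embeddedness, fix a large constant $C_1$, and call $\{\rho\leq C_1\tau_j\}$ the \emph{core} of the $j$-th neck. The explicit form of $u_i$ and $\mathcal C_j$ shows that $M_i$ minus the cores is a graph over $S$ minus one or two disks. It lies above height $t_{i-1}+\tau_{i-1}$ if $i>1$, and below height $t_i-\tau_i$ if $i<m$. The $j$-th core is embedded, projects into the corresponding disk, and lies in the slab $|t-t_j|\leq C\tau_j$, which meets only $M_j$ and $M_{j+1}$. Since $v$ is $o(\hat\tau)$, and is also $C^2$-small at scale $\rho$, this description persists for $\Sigma$.
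\end{proof}

\section{\texorpdfstring{Exponentially many nonplanar minimal $2$-spheres}{Exponentially many nonplanar minimal spheres}}\label{sec:main}

It remains to choose the parameters so that the coefficients $A_i$, $B_i$, $B_i^\pm$ of the function $\mathsf k$ in Proposition~\ref{prop:solve} vanish.

\subsection{Horizontal forces}
At $p_i$, we have $\partial_\theta=f(t_i)e^{\omega(\theta_i)}\partial_{\xi_i^1}$, and
\[
\partial_\theta\mathsf G_{p_{i\pm1}}=J(\varphi_{i\pm1}-\varphi_i)+\varpi'(\theta_i),\qquad\partial_\theta\big(\mathsf G_{p_i}-\log|\xi_i|\big)=\varpi'(\theta_i)-\tfrac12\omega'(\theta_i).
\]
The first formula holds because $|y-p|_0=2|\sin\frac{\theta(y)-\theta(p)}2|$ on $\Gamma$. The second holds because $\xi_i^1$ agrees to second order with a constant multiple of arclength. By \eqref{eq:B} and Proposition~\ref{prop:solve}, the quantities $X_i:=f(t_i)e^{\omega(\theta_i)}(B_i^+-B_i^-)/\tau_i$ satisfy
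\begin{equation}\label{eq:X}
\begin{aligned}
X_i={}&\frac{\tau_{i+1}}{\tau_i}J(\varphi_{i+1}-\varphi_i)+\frac{\tau_{i-1}}{\tau_i}J(\varphi_{i-1}-\varphi_i)+\omega'(\varphi_i)\\
&+\frac{\tau_{i+1}-2\tau_i+\tau_{i-1}}{\tau_i}\,\varpi'(\theta_i)+o(1).
\end{aligned}
\end{equation}

\subsection{Vertical fluxes}
Let $\Sigma_i\subset\Sigma$ be the normal graph over $M_i$, and let $F_i$ be the flux of $\nabla t$ from $\Sigma_i$ to $\Sigma_{i+1}$. Then $F_i=2\pi\tau_i(1+o(1))$ for $0<i<m$, and we set $F_0=F_m=0$. By the Divergence Theorem,
\begin{equation}\label{eq:flux}
F_i-F_{i-1}=I_i+\int_{\Sigma_i}\mathsf k\,\dd t(\nu),\qquad I_i:=\int_{\Sigma_i}\operatorname{tr}_\Sigma\nabla^2t .
\end{equation}
From \eqref{eq:metric}, we have $\operatorname{tr}_\Sigma\nabla^2t=\frac{f'}f(2-|\nabla^\Sigma t|^2)+O(a^{-2})$. Moreover, $|\Sigma_i|=|S|+o(1)$, $\int_{\Sigma_i}|\nabla^\Sigma t|^2=o(1)$, and $t=\bar t_i+o(1)$ on $\Sigma_i$. Thus, \eqref{eq:small} gives
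\begin{equation}\label{eq:I}
I_i=-\frac{2|S|}{a^2}\,\bar t_i+o\Big(\frac\tau m\Big),\qquad\sum_{i=1}^mI_i=-\pi m^2\lambda_m\tau\,\big(\beta_1+o(1)\big).
\end{equation}

Let $\mathsf g(i,j)=\frac1m\min\{i,j\}(m-\max\{i,j\})$ be the Green function of the discrete Dirichlet Laplacian on $\{1,\dots,m-1\}$, and set $\mathsf P_{ij}=\lambda_m\,\mathsf g(i,j)\,s_j/s_i$. Since $(s_j)$ is an eigenvector with eigenvalue $\lambda_m$, the rows of $\mathsf P$ add up to $1$. From $ms_is_j/C\leq\mathsf g(i,j)\leq Cms_i$, we have $s_j^2/Cm\leq\mathsf P_{ij}\leq Cs_j/m$. Consequently,
\begin{equation}\label{eq:doeblin}
\operatorname{osc}(\mathsf Pn)\leq\big(1-\tfrac1C\big)\operatorname{osc}(n)\quad\text{for all }n\in\R^{m-1},\qquad\sum_j\mathsf P_{ij}|\log s_j|\leq C .
\end{equation}
Define
\[
\hat F_i:=\sum_{j\leq i}I_j-\frac im\sum_{j\leq m}I_j=\sum_{j=1}^{m-1}\mathsf g(i,j)(I_j-I_{j+1}).
\]
By the first expression, the error terms in \eqref{eq:I} contribute $o(\tau s_i)$ to $\hat F_i$. For the main terms, we use the second expression together with
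\[
\bar t_{j+1}-\bar t_j=2\tau n_js_j\big(\ell+O(1+|\log s_j|)\big).
\]
Since $4|S|/(a^2\lambda_m)=2\pi/\ell_*$, it follows from \eqref{eq:doeblin} that
\begin{equation}\label{eq:Fhat}
n_i\,\frac{\hat F_i}{F_i}=\frac\ell{\ell_*}\,(\mathsf Pn)_i+o(1).
\end{equation}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Denote by $[\,\cdot\,]$ the nearest point projection onto the range of the parameter in question. Consider the continuous map given by
\begin{gather*}
\varphi\mapsto[\varphi+X],\qquad n_i\mapsto\big[n_i\hat F_i/F_i\big],\qquad\tau\mapsto[\tau n_1],\qquad\alpha_i\mapsto\alpha_i-\frac{B_i^++B_i^-}{2\tau_i},\\
\beta_1\mapsto\beta_1+\frac{\sum_jI_j}{\pi m^2\lambda_m\tau},\qquad\beta_i\mapsto\beta_i-\frac{B_i}{\tau_i}\quad(2\leq i\leq m-1).
\end{gather*}
Fix $C_0$ larger than $1$ plus the bounds on the terms $O(1)$ in \eqref{eq:B}. By \eqref{eq:B}, \eqref{eq:I}, and Proposition~\ref{prop:solve}, the set of parameters is mapped into itself. By Brouwer's Theorem, there is a fixed point. At this point, $B_i=0$, $B_i^++B_i^-=0$, and $\sum_jI_j=0$.

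We claim that $n_i=1+o(1)$ for all $i$. If $n_1\leq1$, then $\min n<2$, and \eqref{eq:Fhat} at an index where $n$ is smallest gives $\min n\geq\frac\ell{\ell_*}\min n-o(1)$. Hence, $\ell/\ell_*\leq1+o(1)$. Similarly, if $n_1\geq1$, then $\ell/\ell_*\geq1-o(1)$. As $\tau=[\tau n_1]$, the inequality $n_1<1$ would force $\ell=2\ell_*$, and $n_1>1$ would force $\ell=\frac12\ell_*$. Both are impossible, so $n_1=1$ and $\ell/\ell_*=1+o(1)$. Now \eqref{eq:doeblin} and \eqref{eq:Fhat} give $\operatorname{osc}(n)\leq(1-\frac1C)\operatorname{osc}(n)+o(1)$, which proves the claim.

In particular, each $n_i$ is in the interior of its range, so $\hat F_i=F_i$. Since $\sum_jI_j=0$, this means that
\begin{equation}\label{eq:balanced}
F_i-F_{i-1}=I_i,\qquad1\leq i\leq m .
\end{equation}
Moreover, $\tau_{i\pm1}/\tau_i=s_{i\pm1}/s_i+o(1)$ and $\tau_{i+1}-2\tau_i+\tau_{i-1}=o(\tau_i)$. Hence, by \eqref{eq:X}, the vector $X$ satisfies the hypotheses of Proposition~\ref{prop:trap} (iii). So $X=0$, and therefore $B_i^+=B_i^-=0$.

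We are left with $\mathsf k=\epsilon_iA_i\mathbf 1_i$ on $\Sigma_i$. By \eqref{eq:flux} and \eqref{eq:balanced}, we have $A_i\int_{\Sigma_i}\mathbf 1_i|\dd t(\nu)|=0$, so $A_i=0$. Thus, $\Sigma_{\mathbf w}:=\Sigma$ is minimal, and it is smooth by elliptic regularity. This requires only that finitely many quantities $o(1)$ be small, which we ensure by fixing $\kappa$ small and then taking $a$ large.

Item (i) and the area bounds hold by construction. Item (ii) follows from Proposition~\ref{prop:trap} (ii), as $L$ is even. Finally, after rescaling, each neck is close to a large, and hence unstable, piece of a catenoid. These $m-1$ pieces are disjoint, which gives the index bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Each $\Sigma_{\mathbf w}$ is nonplanar, since it has negative Gaussian curvature on its necks. By the rigidity of strictly convex hypersurfaces, the isometries of $E(a,b,c,d)$ are restrictions of orthogonal maps. For $a>b$, they act as $(y,t)\mapsto(Oy,\pm t)$, where $O$ is an orthogonal map that preserves $S$.

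The set of points where $\Sigma_{\mathbf w}$ is tangent to $\partial_t$ consists of $m-1$ small closed curves, one near the waist of each neck. Order them by height. By Theorem~\ref{thmB} (ii), we have $\mathbf w_j=0$ if and only if the projections to $S\subset\R^3$ of the curves numbered $i_{j-1}$ and $i_j$ are at distance less than $b$. Hence, an isometry that preserves $t$ can map $\Sigma_{\mathbf w}$ to $\Sigma_{\mathbf w'}$ only if $\mathbf w=\mathbf w'$. So each congruence class contains at most two of these spheres. We conclude that $N(a)\geq2^{k-1}$, and
\[
\liminf_{a\to+\infty}\frac{\log N(a)}a\geq\frac{\kappa\log2}{3L}>0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
Keep $\kappa$ fixed, let $a\to+\infty$, and apply Theorem~\ref{thmB} to the central $k$ letters of the given word. Translate $t$ so that the middle marked neck is at height $0$. Along a subsequence, the metrics \eqref{eq:metric} converge to $\dd t^2+r^2\g$, for some constant $r\in(0,1]$. This metric is homothetic to that of $S\times\R$.

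In any bounded range of heights, the neck sizes $\tau_i$ are bounded from below in terms of $\kappa$, so the estimates of Section~\ref{sec:glue} are uniform. Thus, a subsequence of the spheres converges smoothly to a bi-infinite stack with the description given in the proof of Proposition~\ref{prop:solve}. This limit is a properly embedded minimal annulus of bounded curvature.

As in the previous proof, the congruence class of the annulus determines the word up to countably many choices. If the annulus is invariant under an isometry that translates the $\R$-factor, then a power of this isometry shifts the necks by a multiple of $L$, so the word is periodic. There are uncountably many nonperiodic words.
\end{proof}

\end{document}
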